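\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{mth}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\bfP}{\mathbf P}
\newcommand{\bfE}{\mathbf E}
\newcommand{\bfR}{\mathbf R}
\newcommand{\Qeff}{Q^{\mathrm{eff}}}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Sharp localization of the Coulomb gas]{Sharp localization of the planar Coulomb gas from high to zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far a planar Coulomb gas of $n$ particles reaches beyond its droplet when the inverse temperature $\beta$ varies with $n$. For $(\log n)/n\ll\beta\ll\log n$ the distance is asymptotic to
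$$\sqrt{\frac{\log(n/\beta)}{4c_0\beta n}},$$
where $c_0$ is the least equilibrium density on the boundary. A transition occurs when $\beta$ is of order $\log n$. At lower temperatures, with high probability, all particles lie inside the droplet and avoid a boundary layer of width of order $n^{-1/2}$. Fekete points avoid this layer too.

For slightly smoother data we find the exterior one-point function up to a factor $e^{O(1+\beta)}$. This yields the second-order position of the outermost particle and the law of the extreme spacings throughout the first range, and an explicit Gumbel law when $\beta\to0$ in that range.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $\zeta_1,\dots,\zeta_n\in\C$ be equal charges with energy and law
$$H_n=\sum_{j\ne k}\log\frac1{|\zeta_j-\zeta_k|}+n\sum_jQ(\zeta_j),\qquad
d\bfP_n^\beta=\frac1{Z_n^\beta}e^{-\beta H_n}\,dA^{\otimes n}.$$
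We use the conventions of \cite{A}: $dA=dx\,dy/\pi$ and $\Delta=\partial\bar\partial$, and $\beta=1$ is the determinantal case.

Let $\sigma$ be the equilibrium measure of the potential $Q$. Its support $S$ is the \emph{droplet}. The \emph{effective potential} is
$$\Qeff(\zeta)=Q(\zeta)-\int\log|\zeta-\eta|^2\,d\sigma(\eta)-\mathrm{const},$$
normalized to vanish on $S$. Our standing assumptions are those of \cite{A}.
\begin{enumerate}[label=(\roman*)]
\item $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous, it is $C^2$ in the interior of $\{Q<\infty\}$, and $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$.
\item $S$ lies in that interior.
\item $c_0:=\min_{\partial S}\Delta Q>0$.
\item $\partial S$ has finitely many components.
\item These components are $C^1$ Jordan curves.
\item $\Qeff>0$ off $S$.
\end{enumerate}

Write $\bfR_n^\beta$ for the one-point function with respect to $dA$, and put
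$$\delta(\zeta)=\dist(\zeta,S),\qquad D_n=\max_j\delta(\zeta_j).$$
Ameur's localization theorem \cite[Theorem 2]{A} states that if $\beta n/\log n\to\infty$ and $c<c_0$, then for $t$ up to a small multiple of $\beta n$,
\begin{equation}\label{old}
\bfP_n^\beta\Big(D_n>\sqrt{\tfrac{\log n+\mu_n+t}{c\beta n}}\Big)\le e^{-2t},\qquad \mu_n\lesssim\log\log n+\beta .
\end{equation}
Thoma \cite{T2} later proved $\bfR_n^\beta\le C^{1+\beta}ne^{-\beta n\Qeff}$, which improves \eqref{old}, and he asked for lower bounds on $D_n$. Our aim is to find the true size of $D_n$ as a function of both $n$ and $\beta$.

The relevant length is
$$r=\sqrt{\frac{1+\beta}{\beta n}} .$$
It is of the order of the interparticle distance for $\beta\ge1$ and of the Debye length for $\beta\le1$. It is small exactly when $n$ and $\beta n$ are both large.

\begin{mth}\label{T1}
Assume \textup{(i)--(vi)}. There are $a,C,r_0>0$, depending only on $Q$, such that for all $n$ and $\beta$ with $r\le r_0$,
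\begin{align}
\bfR_n^\beta(\zeta)&\le C(1+\beta)\,n\,e^{-\beta n\Qeff(\zeta)},&&\zeta\in\C,\label{R1}\\
\bfR_n^\beta(\zeta)&\le Ce^{-a\beta}\,n\,e^{-\beta n\Qeff(\zeta)},&&\dist(\zeta,\C\setminus S)\le ar,\label{R2}\\
\bfR_n^\beta(\zeta)&\ge (\delta(\zeta)/r)^{-C(1+\beta)}\,n\,e^{-\beta n\Qeff(\zeta)},&&\delta(\zeta)\ge2r.\label{R3}
\end{align}
\end{mth}

Thus, outside the droplet and in a layer inside it, the exponentially large factor $C^{1+\beta}$ can be replaced by an exponentially small one. This produces the transition in our main result. We refer to the condition
\begin{equation}\label{range}
\beta_nn/\log n\to\infty,\qquad \beta_n/\log n\to0 .
\end{equation}

\begin{mth}\label{T2}
Assume \textup{(i)--(vi)}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $0<c<c_0$ there are $C,t_0>0$ such that for $r,t\in[0,t_0]$,
$$\bfP_n^\beta(D_n>t)\le C\sqrt{n/\beta}\,\exp(-a\beta-2c\beta nt^2).$$
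\item Under \eqref{range},
$$D_n\Big/\sqrt{\frac{\log(n/\beta_n)}{4c_0\beta_nn}}\longrightarrow1\qquad\text{in probability.}$$
\item There are constants $0<\gamma_1\le\gamma_2$ with the following properties. If $\beta_nn\to\infty$ and $\beta_n\le\gamma_1\log n$, then $\bfP_n^{\beta_n}(D_n>0)\to1$. If $n$ is large and $\beta\ge\gamma_2\log n$, then with probability at least $1-1/n$,
\begin{equation}\label{inside}
\zeta_j\in S\quad\text{and}\quad\dist(\zeta_j,\partial S)\ge a/\sqrt n\qquad\text{for all }j.
\end{equation}
For large $n$, every minimizer of $H_n$ satisfies \eqref{inside}.
\end{enumerate}
\end{mth}

Part (a) replaces $\log n+\mu_n$ in \eqref{old} by $\frac14\log(n/\beta)-\frac a2\beta+O(1)$. By (b), the first term is optimal. For $\beta\ge\gamma_2\log n$, \eqref{old} gives $D_n=O(n^{-1/2})$, whereas (c) gives $D_n=0$. The first condition in \eqref{range} is needed for $D_n$ to tend to zero; see Section~\ref{concl}.

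For finer statements we add one assumption.
\begin{enumerate}[label=(\roman*),start=7]
\item $Q$ is $C^3$ near $\partial S$, and $\partial S$ is $C^2$.
\end{enumerate}
For $\zeta\notin S$, let $\zeta^*$ denote a nearest point of $S$.

\begin{mth}\label{T3}
Assume \textup{(i)--(vii)}. There is $\varrho>0$ such that, uniformly for $r\le r_0$ and $2r\le\delta(\zeta)\le\varrho$,
$$\bfR_n^\beta(\zeta)=n\,(\delta(\zeta)/r)^{-\beta}\,e^{-\beta n\Qeff(\zeta)}\,e^{O(1+\beta)}.$$
If $\beta\to0$, $\delta(\zeta)\to0$ and $\delta(\zeta)/r\to\infty$, then the last factor equals $(1+o(1))\Delta Q(\zeta^*)/e$.
\end{mth}

The extreme particles are therefore best measured by $\Qeff$, which is asymptotic to $2\Delta Q(\zeta^*)\delta(\zeta)^2$ near $S$. Let $Y_1\ge Y_2\ge\cdots$ be the numbers $\beta n\Qeff(\zeta_j)$ in decreasing order, and put
$$m_n=\frac12\log\frac n{\beta_n}-\frac{1+\beta_n}2\log\frac{\log(n/\beta_n)}{1+\beta_n}.$$

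\begin{mth}\label{T4}
Assume \textup{(i)--(vii)} and \eqref{range}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The sequence $(Y_1-m_n)/(1+\beta_n)$ is tight.
\item For each $k$, the variables $i(Y_i-Y_{i+1})$, $1\le i\le k$, converge jointly in law to independent exponential variables of mean $1$.
\item If $\beta_n\to0$, the points $Y_j-m_n$ converge to a Poisson process of intensity $\Gamma e^{-t}dt$, and
$$\bfP_n^{\beta_n}(Y_1\le m_n+t)\to\exp(-\Gamma e^{-t}),\qquad \Gamma=\frac1{2\pi e}\int_{\partial S}\sqrt{\Delta Q}\,|d\zeta| .$$
\end{enumerate}
\end{mth}

\subsection*{Plan of this paper}
Section~\ref{prep} introduces the rescaled gas and the identities on which the proofs rest. Theorems~\ref{T1} and~\ref{T2} are proved in Sections~\ref{S1} and~\ref{S2}. Section~\ref{S3} derives Theorems~\ref{T3} and~\ref{T4} from two lemmas, which are proved in the appendices. Section~\ref{concl} discusses earlier work and what is left undecided here.

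\section{Preparation}\label{prep}

We write $D(z,t)$ for the closed disc, $\HH=\{\re z<0\}$, and $\ell(z)=\log|z|^2$. The average of a function over a unit disc is denoted by
$$\wh f(z)=\int_{D(z,1)}f\,dA .$$
Thus $\wh\ell=\ell$ outside the unit disc, and $\wh\ell(z)=|z|^2-1$ inside it.

\subsection{The obstacle problem}
We use the standard facts that $d\sigma=\Delta Q\,\1_S\,dA$ and that $\ell*\sigma$ is $C^{1,1}$; see \cite{ST,HM}. The next lemma refines \cite[Lemma 2.1]{A}.

\begin{lem}\label{blow}
Let $p_k\in\partial S$ tend to $p$, let $N_k\in\C$ be the outer unit normal at $p_k$, and let $t_k\downarrow0$. Then
$$t_k^{-2}\Qeff(p_k+t_kN_kz)\to2\Delta Q(p)(\re z)_+^2\qquad\text{in }C^1_{\rm loc}.$$
In particular, as $\delta(\zeta)\downarrow0$,
$$\Qeff(\zeta)=(2\Delta Q(\zeta^*)+o(1))\delta(\zeta)^2,\qquad\nabla\Qeff(\zeta)=4\Delta Q(\zeta^*)(\zeta-\zeta^*)+o(\delta(\zeta)).$$
\end{lem}

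\begin{proof}
The rescaled functions are locally bounded in $C^{1,1}$. By (v), any limit vanishes on $\HH$ and has Laplacian $\Delta Q(p)\1_{\C\setminus\HH}$. Its difference with the stated function is harmonic in $\C$ and zero on $\HH$, hence zero. For the last assertions take $z=1$.
\end{proof}

Together with (i) and (vi), this gives $\Qeff\ge c\min(\delta^2,1)$ everywhere and $\Qeff\ge c\log|\zeta|$ near infinity. The set $\{0<\delta<t\}$ has area $O(t)$ for $t\le1$. Hence
\begin{equation}\label{lap}
\int_{\C\setminus S}e^{-N\Qeff}\,dA\le C/\sqrt N\qquad(N\ge C).
\end{equation}
Fix $\varrho>0$ and $M$ such that $Q$ is $C^2$, with $|\Delta Q|\le M$, on $\{\delta\le3\varrho\}$.

\subsection{The random potential}
From now on $r$ is small and lengths are measured in units of $r$. Put
$$b=1+\beta,\qquad q=\beta/b,\qquad z_j=\zeta_j/r,\qquad K=S/r,$$
$$d(z)=\dist(z,K),\qquad V(z)=r^{-2}\Qeff(rz),\qquad\kappa(z)=\Delta Q(rz).$$
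Then $bq=\beta$, $\beta nr^2=b$ and $qnr^2=1$. The measures $\mu=q\sum_j\delta_{z_j}$ and $\tau=\kappa\1_K\,dA$ have the same mass. Define
$$h=\ell*(\mu-\tau),\qquad h_j=h-q\,\ell(\cdot-z_j).$$
The function $h_j$ does not depend on $z_j$. The Gibbs density is proportional to
\begin{equation}\label{dens}
\exp\Big(\beta\sum_{i<j}\ell(z_i-z_j)-b\sum_jr^{-2}Q(rz_j)\Big).
\end{equation}
This is $e^{b(h_j-V)(z_j)}$ times a function of the other particles.

The function $h_j$ is subharmonic off $K$, and $h_j+M|\cdot-z|^2$ is subharmonic in $\C$ for each $z$. Consequently
\begin{equation}\label{mean}
e^{bh_j(z)}\le t^{-2}e^{bMt^2}\int_{D(z,t)}e^{bh_j}\,dA\qquad(t>0).
\end{equation}

\subsection{Exact identities}
We need two kinds of conditioned gas.
\begin{itemize}
\item In the \emph{pinned} gas $\bfP_X$, the first particles are fixed at the points of a finite set $X\subset\{V<\infty\}$. Here we put $U=\C$.
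\item In the \emph{confined} gas $\bfP^U$, all particles are conditioned to lie in a Borel set $U\supset K$. Here we put $X=\emptyset$.
\end{itemize}
Fix $k\ge0$ and $\eps>0$. A gas is \emph{admissible} if it is pinned at no more than $k$ points, or if it is confined by an event of probability at least $\eps$. Unless we say otherwise, constants, and the required smallness of $r$, may depend on $Q,k,\eps$, but not on $n$ or $\beta$.

Particles that are not pinned are called \emph{free}. Let $n'$ be their number and $\mu'$ their part of $\mu$. The density of $\bfE\mu'$ is $\rho=Fe^{-bV}\1_U$, where
$$F(x)=qn'\,\bfE\bigg[\frac{e^{bh_n(x)}}{\int_Ue^{b(h_n-V)}dA}\bigg],\qquad x\in\C.$$
We write $F_X$, $\rho_X$ or $F^U$ when needed. For the original gas, $\rho(z)=\bfR_n^\beta(rz)/n$.

Up to a constant, $F(x)$ is the integral of $e^{bh_n(x)}$ against \eqref{dens} with the terms containing $z_n$ deleted. By (i), the bound $|z-w|\le(1+|z|)(1+|w|)$ and dominated convergence, $F$ is continuous and $O(|x|^{-2\beta})$ at infinity. It is subharmonic off $K$, as was observed in \cite{T2}.

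\begin{lem}
For measurable $g\ge0$,
\begin{equation}\label{I1}
\bfE\Big[q\sum_{j\ \rm free}g(z_j)e^{b(h_j(x)-h_j(z_j))}\Big]=F(x)\int_Uge^{-bV}dA.
\end{equation}
If $x\notin X$, $V(x)<\infty$ and $h^\circ=h-q\ell(\cdot-x)$, then
\begin{equation}\label{I2}
F_X(y)=F_X(x)\,\bfE_{X\cup\{x\}}\big[e^{b(h^\circ(y)-h^\circ(x))}\big].
\end{equation}
For an admissible confined gas,
\begin{equation}\label{I3}
q^{-1}\int_{\C\setminus U}F^Ue^{-bV}dA\le1/\eps .
\end{equation}
\end{lem}

\begin{proof}
For \eqref{I1}, integrate first in $z_j$; this is the Lagrange polynomial identity of \cite{A0,A}. Formula \eqref{I2} restates the definition of $F_X$. The left side of \eqref{I3} is the probability that exactly one particle of the original gas lies off $U$, divided by the probability that none does.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S1}

\subsection{The uniform bound}
The following argument is a variant, using dilations, of Thoma's overcrowding estimate \cite{T1}.

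\begin{lem}\label{unif}
Every pinned gas satisfies $F_X\le Cb$ on $\C$, with $C=C(Q)$.
\end{lem}

\begin{proof}
Place the origin at a point of $K$. Let $N_R$ count the free particles in $D(0,R)$, where $1\le R\le\varrho/r$. Let $G(\mathbf w)$, $\mathbf w\in\C^m$, be their $m$-point function multiplied by $e^{bM|\mathbf w|^2}$.

For $\mathbf w\in D(0,R)^m$, \eqref{dens} shows that $t\mapsto|t|^{-\beta m(m-1)}G(t\mathbf w)$ is an average of logarithmically subharmonic functions on $|t|\le2$. Compare its means over $|t|=1$ and $|t|=2$, and integrate in $\mathbf w$. With $(N)_m$ denoting the falling factorial, we obtain
$$\bfE(N_R)_m\le\big(2^{-\beta(m-1)-2}e^{4bMR^2}\big)^m\,\bfE(N_{2R})_m .$$
For a large constant $A$ and $m\ge AR^2/q$, the expression in parentheses is at most $1/8$. Since $(N-m)_+^m\le(N)_m\le N^m$, the $L^m$ norms then satisfy
$$\|N_R\|_m\le m+\tfrac18\|N_{2R}\|_m .$$

Put $\nu_i=4^i\lceil A/q\rceil$ and $\alpha_i=\|N_{2^i}\|_{\nu_i}/\nu_i$. Then $\alpha_i\le1+\alpha_{i+1}/2$ as long as $2^i\le\varrho/r$. At the first index beyond this range, $\alpha_i\le n/\nu_i\le1/(A\varrho^2)$. Hence $\alpha_0\le C$, and so $\int_{D(0,1)}\rho\,dA\le C$.

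The function $\rho e^{bM|z|^2}$ is subharmonic near $D(0,1)$. Averaging over $D(0,b^{-1/2})$ gives $F(0)=\rho(0)\le Cb$. The maximum principle extends this bound from $K$ to $\C$.
\end{proof}

This proves \eqref{R1}. Confinement increases $\rho$ by a factor at most $1/\eps$, and $V\ge c$ where $d\ge1$. Therefore every admissible gas satisfies
\begin{equation}\label{ext}
b\rho\le C(Q)\,\eps^{-1}e^{-bV/2}\qquad\text{where }d\ge1 .
\end{equation}

\subsection{Oscillation of the potential}
Given $p\in\partial K$, put
$$\lambda(z)=\log(2+|z-p|),\qquad\psi(z)=(1+|z-p|^2)^{-2},$$
so that $\int\psi\,dA=1$. Define the random variables
$$\Theta=q\sum_{j\ \rm free}\psi(z_j)\int e^{b(h_j-h_j(z_j))}\psi\,dA,\qquad T=1+\frac1b\log^+\Theta .$$
By \eqref{I1} and Lemma~\ref{unif}, $\bfE\Theta\le C(Q)b/\eps$ for every admissible gas. Thus
\begin{equation}\label{tail}
\bfE e^{b(T-1)}\le1+C(Q)b/\eps ,
\end{equation}
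and each moment of $T$ is bounded uniformly. The next lemma is deterministic.

\begin{lem}\label{oscl}
There is $C=C(Q,k)$ such that for all $z\in\C$,
\begin{equation}\label{osc}
\int_{D(z,1)}|h-\wh h(p)|\,dA+\mu(D(z,1))\le C(T+\lambda(z)).
\end{equation}
Moreover, there is a point $z_*$ with $\lambda(z_*)\le CT$ and $\mu'(D(z_*,1))\ge\psi(z_*)$.
\end{lem}

\begin{proof}
Let $A>k+1$ be a constant, to be chosen later. Let $\nu$ be the restriction of $\tau$ to the disc about $p$ of $\tau$-mass $A$. The radius of this disc is at most $C_A$. Set
$$\Psi=\wh\ell*\Big(\nu-q\sum_{x\in X}\delta_x\Big)-\log(1+|\cdot-p|^2)+\mathrm{const},\qquad\Psi(p)=0 .$$
Since $|\wh\ell(z-x)-\wh\ell(p-x)|\le2\lambda(z)+C$ for all $x$, we have
$$2(A-k-1)\lambda-C_A\le\Psi\le C_A\lambda .$$
As $\wh h\to0$ at infinity, $\wh h+\Psi$ attains its minimum at some point $z_*$. We have
$$\Delta(\wh h+\Psi)(z)\le\mu'(D(z,1))-\psi(z),$$
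and the right side is upper semicontinuous. The minimum principle forces $\mu'(D(z_*,1))\ge\psi(z_*)$.

By the definition of $\Theta$, some free particle $z_j\in D(z_*,1)$ therefore satisfies
$$\int e^{b(h_j-h_j(z_j))}\psi\,dA\le Ce^{bT}\psi(z_*)^{-2}.$$
Now \eqref{mean} with $t=1$ gives
$$h_j(z)-h_j(z_j)\le C(T+\lambda(z_*)+\lambda(z))\qquad(z\in\C).$$
The mean of $h_j-h_j(z_j)$ over $D(z_j,2)$ is at least $-2M$. With the upper bound just proved, this bounds its $L^1$ norm on that disc by $C(T+\lambda(z_*))$. In particular $h_j(z_j)\le\wh h_j(z_*)+C(T+\lambda(z_*))$. Adding back $q\ell(\cdot-z_j)$, we get
\begin{equation}\label{up}
h(z)\le\wh h(z_*)+C_1(T+\lambda(z_*)+\lambda(z)),
\end{equation}
where $C_1$ does not depend on $A$.

By minimality and \eqref{up},
$$\Psi(z_*)\le\wh h(p)-\wh h(z_*)\le C_1(T+\lambda(z_*)+2).$$
Choosing $A=k+2+C_1$ gives $\lambda(z_*)\le CT$. Minimality also gives $\wh h(z)\ge\wh h(z_*)-C\lambda(z)$. Together with \eqref{up}, this proves the bound on $h$ in \eqref{osc}. The bound on $\mu=\Delta h+\tau$ follows by testing against a smooth bump function.
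\end{proof}

\subsection{The boundary layer}
We show next that a particle very close to $\partial K$ can usually lower its energy by a fixed amount.

\begin{lem}\label{gap}
There is $\eta\in(0,1)$ such that the following holds for $X=\emptyset$, $\beta\ge1$ and $r\le\eta$. If $p\in\partial K$, $T\le2$ and $|z_j-p|\le\eta$, then
$$\sup_{D(p,1)}h_j\ge h_j(z_j)+\eta .$$
\end{lem}

\begin{proof}
Suppose that there are counterexamples with $\eta\to0$. Choose coordinates in which $p=0$ and the outer normal is $1$. The functions $h_j-\wh h(0)$ are bounded in $L^1_{\rm loc}$ by \eqref{osc}, and they become subharmonic when $M|z|^2$ is added. A subsequence therefore converges in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}. Let $u$ be the upper semicontinuous version of the limit. Then
\begin{equation}\label{growth}
\int_{D(z,1)}|u|\,dA\le C\lambda(z),\qquad\Delta u=\mu_\infty-\kappa_0\1_\HH ,
\end{equation}
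with a constant $\kappa_0>0$. Since $q\ge1/2$, \eqref{osc} bounds the number of particles in each compact set. So $\mu_\infty$ is a locally finite sum of point masses.

The sub-mean inequality gives $\limsup(h_j(z_j)-\wh h(0))\le u(0)$. Hence $u\le u(0)$ almost everywhere in $D(0,1)$. In particular $u(0)$ is finite, and $0$ is not an atom of $\mu_\infty$.

The function $u+2\kappa_0(\re z)_-^2$ is harmonic off the atoms. Thus $u$ is $C^1$ near its local maximum at $0$, so $\nabla u(0)=0$. It is also harmonic in a small half-disc to the right of $0$. By Hopf's lemma it is constant there. The complement of the atoms is connected, so unique continuation gives $u=u(0)-2\kappa_0(\re z)_-^2$ on it. This contradicts \eqref{growth}.
\end{proof}

We can now prove \eqref{R2}. By \eqref{R1} we may assume $\beta\ge1$. If $T\le2$ and $z_j\in D(p,\eta)$, then Lemma~\ref{gap} and \eqref{mean} with $t=b^{-1/2}$ give
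$$1\le Cbe^{-b\eta}\int_{D(p,2)}e^{b(h_j-h_j(z_j))}dA .$$
Sum over these $j$ and apply \eqref{I1} and Lemma~\ref{unif}. On the event $T>2$ use \eqref{osc} and \eqref{tail} instead. The result is
$$\int_{D(p,\eta)}\rho\,dA\le Cb^2e^{-b\eta}+C\,\bfE[T\1_{T>2}]\le Cb^2e^{-b\eta}.$$
Averaging over discs of radius $\eta/(2\sqrt b)$, as in Lemma~\ref{unif}, gives $F\le Cb^3e^{-b\eta}$ on $K\cap D(p,\eta/2)$. Since $p\in\partial K$ is arbitrary, the maximum principle extends this bound to $\C\setminus K$. This proves \eqref{R2} with $a=\eta/2$.

\subsection{The lower bound}
Let $p\in\partial K$, $d(x)\ge2$, $y\in\C$, and let $g\ge0$ satisfy $\int ge^{-bV}dA\le1$. We have
$$|x-z_j|\le|x-p|e^{\lambda(z_j)},\qquad h_j(z_j)\le\wh h(z_j)+q+M\1_{\{d(z_j)<1\}}.$$
Inserting these bounds in \eqref{I1} gives
\begin{equation}\label{low}
F(x)\ge|x-p|^{-2\beta}\,\bfE\big[e^{b(h(x)-\wh h(y))}\,\Xi\big],
\end{equation}
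where
$$\Xi=\int g\exp\Big(b\big(\wh h(y)-\wh h\big)-\beta(1+2\lambda)-bM\1_{\{d<1\}}\Big)\,d\mu' .$$
If $D(x,1)$ contains no pinned point, then also
\begin{equation}\label{smooth}
0\le\bfE[\wh h(x)-h(x)]=\int(\wh\ell-\ell)(x-z)\rho(z)\,dA(z)\le C\sup_{D(x,1)}\rho .
\end{equation}

Now let $X=\emptyset$. Take $y=p$ nearest to $x$, and $g=\psi$. The particles in $D(z_*,1)$ alone give $\Xi\ge e^{-CbT}$, by Lemma~\ref{oscl}. Jensen's inequality in \eqref{low}, with \eqref{osc}, \eqref{smooth} and \eqref{ext}, yields
$$\log F(x)\ge-Cb(\log d(x)+\bfE T)-C/\eps ,$$
where $C=C(Q)$. By \eqref{tail}, $b\,\bfE T\le Cb+\log(1/\eps)$. Hence
\begin{equation}\label{crude}
F^U(x)\ge c_\eps\,d(x)^{-Cb}\qquad(d(x)\ge2),
\end{equation}
with $C$ independent of $\eps$. The case $U=\C$ gives \eqref{R3}. \qed

\section{Proof of Theorem \ref{T2}}\label{S2}

Put $\Lambda=\log(n/\beta)$, and note that
\begin{equation}\label{count}
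(qr)^{-1}=\sqrt b\,e^{\Lambda/2}.
\end{equation}

\subsection{The tail bound}
Take $c<c'<c_0$. For small $t$, Lemma~\ref{blow} and (vi) give $\Qeff\ge2c't^2$ on $\{\delta>t\}$. By \eqref{R2}, the expected number of particles in this set is at most
$$Cne^{-a\beta}e^{-2c\beta nt^2}\int_{\C\setminus S}e^{-(1-c/c')\beta n\Qeff}dA .$$
Part (a) now follows from \eqref{lap}.

\subsection{The size of $D_n$}
The upper bound in (b) follows from (a). For the lower bound, fix $\eta\in(0,1)$ and put $t=(1-\eta)\sqrt{\Lambda/(4c_0b)}$. By \eqref{range}, $\Lambda\to\infty$, $t\to\infty$ and $rt\to0$. Suppose that $\bfP_n^\beta(D_n\le rt)\ge\eps$ along a subsequence, and confine the gas to $U=\{d\le t\}$.

Choose a point of $\partial S$ where $\Delta Q=c_0$. In a small fixed neighbourhood of it, $\partial S$ is a graph and $\Qeff\le2c_0(1+\eta/2)\delta^2$. Let $W$ be the part of the rescaled neighbourhood where $t<d<(1+\eta/2)t$. Since $d$ is $1$-Lipschitz, integration along lines transversal to the graph shows that $W$ has area at least $c/r$.

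On $W$ we have $bV\le e^{-\eta/2}\Lambda/2$. By \eqref{crude} we also have $F^U\ge e^{-o(\Lambda)}$ there, because $b\log(\Lambda/b)=o(\Lambda)$. Then \eqref{I3} and \eqref{count} give
$$1/\eps\ge c\exp\big((1-e^{-\eta/2})\Lambda/2-o(\Lambda)\big)\to\infty,$$
a contradiction. This proves (b).

\subsection{The transition}
Suppose that $\bfP_n^\beta(D_n=0)\ge\eps$ along a subsequence. The same argument with $U=K$ and $W=\{2<d<3\}$ gives $1/\eps\ge c_\eps e^{\Lambda/2-Cb}$, with $C=C(Q)$. This is impossible for large $n$ if $\beta\le\gamma_1\log n$ and $\gamma_1<1/(2C)$.

For $\beta\ge1$ we have $n^{-1/2}\le r\le2n^{-1/2}$. So \eqref{R2} and \eqref{lap} give
\begin{equation}\label{fail}
\bfP_n^\beta\big(\eqref{inside}\text{ fails}\big)\le C\sqrt n\,e^{-a\beta}.
\end{equation}
We may therefore take $\gamma_2=2/a$.

Finally, fix a large $n$ and a minimizer of $H_n$. Each of its points $z_j$ maximizes $h_j-V$. We have $\sup_\C h_j=\max_Kh_j$ by the maximum principle, and $V>0$ off $K$. Hence $z_j\in K$, and $H_n$ is continuous near the minimizer. Every neighbourhood of the minimizer thus has probability $e^{-o(\beta)}$ as $\beta\to\infty$. The set where \eqref{inside} fails is open, so by \eqref{fail} it contains no minimizer. \qed

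\section{Proofs of Theorem \ref{T3} and Theorem \ref{T4}}\label{S3}

Assume (vii). Decrease $\varrho$ so that $Q$ is $C^3$ within distance $3\varrho$ of $\partial S$, $\delta$ is $C^2$ on $\{0<\delta\le3\varrho\}$, and each boundary point lies on a disc of radius $\varrho$ contained in $S$. Write $z^*$ for the point of $K$ nearest to $z$.

The first lemma shifts the potential near a boundary point at the optimal cost. For a map $\Phi$ and a function $G$ of the configuration, write $G^\Phi=G(\Phi(z_1),\dots,\Phi(z_n))$.

\begin{lem}\label{move}
Fix $L\ge2$. Let $p\in\partial K$ and $C_L\le s\le\varrho/r$, and consider an admissible gas with $D(p,s)\subset U\setminus X$. For either choice of sign there is a diffeomorphism $\Phi$ of $\C$, with $|\Phi(z)-z|\le1$ everywhere and $\Phi(z)=z$ unless $L+1<|z-p|<s$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\wh h^\Phi(z)=\wh h(z)\pm2q\log s+O_L\big(q(T+\lambda(z))^2\big)$ for all $z$;
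\item $h^\Phi(x)=h(x)+O_L(qT)$ for $|x-p|\ge2s$;
\item $\log\bfE G\ge\bfE\log G^\Phi-\beta\log s-C_L\beta$ for every $G\ge0$ for which the negative part of $\log G^\Phi$ is integrable.
\end{enumerate}
\end{lem}

The second lemma describes the boundary layer at high temperature. For $d(y)=L\ge2$ put
$$g_0=\frac{\1_{D(y,1)}}{\int_{D(y,1)}e^{-bV}dA},\qquad\Xi_0=\int g_0\,e^{b(\wh h(y)-\wh h)}d\mu' .$$

\begin{lem}\label{mf}
There are numbers $\eta_L$, tending to $0$ as $L\to\infty$, with the following property. Fix $L$ and let $\beta,r\to0$. Uniformly in $y$ and in the admissible pinned gas, $\log\wh F(y)$ is eventually within $\eta_L$ of $\log(\kappa(y^*)/e)$. The same holds for $\log\Xi_0$ with probability tending to $1$.
\end{lem}

\subsection{Proof of Theorem \ref{T3}}
The range $2r\le\delta\le Cr$ is covered by Theorem~\ref{T1}. The remaining range is the case $X=\emptyset$, $U=\C$ of the following proposition.

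\begin{prop}\label{sharp}
Fix $A\ge1$. Let $C_A\le d(x)\le\varrho/r$, and consider an admissible gas with $d\ge d(x)/A$ on $X\cup(\C\setminus U)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the gas is pinned, then $F(x)\le e^{Cb}d(x)^{-\beta}$.
\item If $\dist(x,X)\ge d(x)$, then $F(x)\ge e^{-Cb}d(x)^{-\beta}$.
\item If both conditions hold, and $\beta\to0$, $d(x)\to\infty$, $rd(x)\to0$, then $F(x)=(1+o(1))\,e^{-1}\kappa(x^*)d(x)^{-\beta}$.
\end{enumerate}
Here $C$ may depend on $A$.
\end{prop}

\begin{proof}
Fix $L\ge2$, let $d(x)$ be large in terms of $L$ and $A$, and put $s=d(x)/(3A)$. Let $\Omega$ be the component of $\{d>L\}$ containing $x$, and let $\omega$ be its harmonic measure at $x$.

Beurling's estimate \cite{GM} says that Brownian motion started at distance $t_1$ from a continuum of diameter at least $t_2$ travels a distance $t_2$ without hitting it with probability $O(\sqrt{t_1/t_2})$. The components of $\partial K$ have diameter at least $c/r$, and $\partial\Omega\subset D(x,C/r)$. Hence
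\begin{equation}\label{beur}
\omega(\{y:|y-x|>t\,d(x)\})\le Ct^{-1/2}\qquad(t\ge1).
\end{equation}
For $y\in\partial\Omega$ we apply Lemma~\ref{move} with $p=y^*$.

\smallskip
\emph{Upper estimate.} We may assume $x\notin X$, since $F$ vanishes on $X$. By \eqref{I2}, Jensen's inequality on $D(y,1)$, and $h^\circ(x)\le\wh{h^\circ}(x)$,
$$\wh F(y)\ge F(x)\,\bfE_{X\cup\{x\}}\exp\big(b\wh{h^\circ}(y)-b\wh{h^\circ}(x)\big).$$
Lemma~\ref{move} with the plus sign gains $2\beta\log s$ in the exponent at the cost $\beta\log s$. Thus
$$\log\wh F(y)\ge\log F(x)+b\,\bfE_{X\cup\{x\}}\big[\wh{h^\circ}(y)-\wh{h^\circ}(x)\big]+\beta\log s-C_L\beta .$$
The function $\wh{h^\circ}$ is subharmonic and bounded above in $\Omega$. So the expectation has nonnegative $\omega$-average, and
\begin{equation}\label{U}
\log F(x)+\beta\log d(x)\le\int\log\wh F\,d\omega+C_L\beta .
\end{equation}
Taking $L=2$ and using Lemma~\ref{unif} proves (a).

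\smallskip
\emph{Lower estimate.} We first show that, with $C$ independent of $L$,
\begin{equation}\label{green}
\bfE\Big[\int\wh h\,d\omega-h(x)\Big]\le C(e^{-L}+q).
\end{equation}
By \eqref{smooth} and \eqref{ext}, we may replace $h(x)$ by $\wh h(x)$. Let $\mathcal G(z)\sim-\ell(z-x)$ be the Green function of $\Omega$ with pole $x$. The expectation is then
$$\int_\Omega\mathcal G(z)\Big(\wh\rho(z)+q\sum_{x'\in X}\1_{D(x',1)}(z)\Big)dA(z).$$
The set $K$ contains a disc of radius $d(x)$ passing through $x^*$. Comparison with the exterior of this disc gives $\mathcal G(z)\le C$ for $|z-x|\ge d(x)/2$. Hence the pinned points contribute $O(q)$. By \eqref{ext}, the region $d>2\varrho/r$ contributes $O(e^{-c/r^2})=O(e^{-L})$.

On the rest of $\Omega$ we have $\wh\rho\le Ce^{-d}$. Let $f$ vanish on $[2\varrho/r,\infty)$ and satisfy $f''(t)=e^{-t}$ for smaller $t$, with $f\in C^1$. Then $0\le f(t),-f'(t)\le e^{-t}$. Since $\Delta d=O(r)$, we have $\Delta(f\circ d)\ge e^{-d}/8$ in this region. Green's formula gives
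$$\int_\Omega\mathcal G\,\Delta(f\circ d)\,dA=f(L)-f(d(x))\le e^{-L}.$$
This proves \eqref{green}.

Now use \eqref{low} with $g=(1-1/L)g_0+\psi/L$, and Lemma~\ref{move} with the minus sign:
$$\log F(x)\ge-2\beta\log|x-y^*|+b\,\bfE[h(x)-\wh h(y)]+\bfE\log\Xi^\Phi+\beta\log s-C_L\beta .$$
By \eqref{beur}, $\int\log|x-y^*|\,d\omega\le\log d(x)+C$. With \eqref{green} we obtain
\begin{equation}\label{Lo}
\log F(x)+\beta\log d(x)\ge\int\bfE\log\Xi^\Phi\,d\omega-C_L\beta-Cbe^{-L}.
\end{equation}
The term $\pm2q\log s$ in Lemma~\ref{move}(a) cancels in the differences $\wh h(y)-\wh h(z)$ that occur in $\Xi$. Keeping only the particles in $D(z_*,1)$, or only those in $D(y,1)$ (which $\Phi$ fixes), we get respectively
\begin{equation}\label{xi}
\log\Xi^\Phi\ge-C_LbT^2,\qquad\log\Xi^\Phi\ge\log\big((1-1/L)\Xi_0\big)-C_L\beta T^2 .
\end{equation}
The first bound, with $L=2$, proves (b).

\smallskip
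\emph{The constant.} In case (c), \eqref{beur} gives $\int\log\kappa(y^*)\,d\omega=\log\kappa(x^*)+o(1)$. Insert Lemma~\ref{mf} in \eqref{U}. In \eqref{Lo}, use Lemma~\ref{mf} and the second bound in \eqref{xi}. The first bound in \eqref{xi} is a uniformly integrable minorant, so the exceptional event contributes $o(1)$. For fixed $L$, the quantity $\log(F(x)d(x)^\beta e/\kappa(x^*))$ is thus bounded in absolute value by $\eta_L+C/L+o(1)$. Let $L\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
Put $d_n=\sqrt{\Lambda/b}$. By \eqref{range}, $d_n\to\infty$, $rd_n\to0$ and $m_n\sim\Lambda/2$. By \eqref{R2} and \eqref{lap}, the expected number of particles with $bV\ge\Lambda$ is $O(e^{-\Lambda/4})$. We may therefore work in the shells
$$W_t=\{m_n+t<bV<\Lambda\},\qquad t=O(b),$$
on which $d\asymp d_n$.

Use the coordinates $\zeta=rz^*\in\partial S$ and $v=bV(z)$. Lemma~\ref{blow} and \eqref{count} give
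\begin{equation}\label{jac}
q^{-1}dA=(1+o(1))\,\frac{e^{\Lambda/2}\,|d\zeta|\,dv}{\pi\sqrt{8\Delta Q(\zeta)v}} .
\end{equation}
On $W_t$ we have $d^{-\beta}=e^{O(\beta)}(\Lambda/b)^{-\beta/2}$. Also $b^{-1/2}=e^{O(\beta)}$. By the definition of $m_n$,
\begin{equation}\label{mass}
q^{-1}\int_{W_t}e^{-1}\kappa(z^*)\,d^{-\beta}e^{-bV}dA=(1+o(1))\,e^{O(\beta)}\,\Gamma e^{-t},
\end{equation}
where the constant in $O(\beta)$ depends only on $Q$.

\smallskip
\emph{Part (a).} Fix $t>0$. Proposition~\ref{sharp}(a) and \eqref{mass} give
$$\bfP(Y_1>m_n+tb)\le e^{(C-t)b}+o(1).$$
Suppose that $\bfP(Y_1\le m_n-tb)\ge\eps$ along a subsequence, and confine the gas to $U=\{bV\le m_n-tb\}$. Then \eqref{I3}, Proposition~\ref{sharp}(b) and \eqref{mass} give $1/\eps\ge e^{(t-C_\eps)b}$. So $t$ is bounded in terms of $\eps$, which proves tightness.

\smallskip
\emph{Part (c).} The $k$-point function of the gas is $\prod_{i=1}^kq^{-1}\rho_{\{x_1,\dots,x_{i-1}\}}(x_i)$. On $W_t^k$, apply Proposition~\ref{sharp}(c) when all mutual distances exceed a large multiple of $d_n$. By Proposition~\ref{sharp}(a) and \eqref{jac}, the other $k$-tuples contribute $O(rd_n)=o(1)$ to the integral. By \eqref{mass}, the joint factorial moments of the numbers of points $Y_j-m_n$ in disjoint intervals bounded from below converge to those of the stated Poisson process. This proves (c).

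\smallskip
\emph{Part (b).} For $\beta_n\to0$ this follows from (c). By passing to subsequences, we may assume that $\beta_n$ is bounded below.

Call a particle $z_j$ \emph{good} if there is no other particle in $D(z_j,2)$ and $|\nabla h_j|\le C\sqrt{d_n}$ on $D(z_j,1)$. Pin a particle at $x\in W_t$ and take $p=x^*$. By \eqref{ext}, another particle lies in $D(x,2)$ with probability at most $Ce^{-cbd_n^2}$. By \eqref{tail}, $T>\sqrt{d_n}$ with probability at most $Cbe^{-b(\sqrt{d_n}-1)}$. If neither event occurs, the pinned particle is good, by \eqref{osc} and the gradient estimate for harmonic functions. The expected number of particles in $W_t$ is $e^{O(b)}$. So with probability tending to $1$, all of them are good.

Move a bounded number of good particles along their normals, changing their values of $bV$ by bounded amounts. Each moves by $O(1/(bd_n))$. The Jacobian is $1+o(1)$ by \eqref{jac}. By \eqref{dens}, the density is multiplied by $(1+o(1))e^{-\Sigma}$, where $\Sigma$ is the total increase of $bV$.

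Suppose that $(Y_k-m_n)/b$ is tight, as it is for $k=1$. Then the $k$ outermost particles are good with probability tending to $1$. Fix $t_1,\dots,t_k\ge0$. Raising $Y_i$ by $t_i+\dots+t_k$, for $i\le k$, is an injective operation that increases each gap $Y_i-Y_{i+1}$ by $t_i$. The opposite move is injective on the event that these gaps exceed $t_1,\dots,t_k$. The two moves give the two inequalities in
$$\bfP(Y_i-Y_{i+1}>t_i,\ i\le k)\to\exp\Big(-\sum_{i\le k}it_i\Big).$$
In particular $(Y_{k+1}-m_n)/b$ is tight, and (b) follows by induction. \qed

\section{Concluding remarks}\label{concl}

\subsection{Very high temperatures}
Suppose that $Q$ is finite and continuous, and that $\beta_nn/\log n\to\gamma\in(0,\infty)$. Then
$$\max_j\Qeff(\zeta_j)\to1/\gamma\qquad\text{in probability,}$$
so $D_n$ does not tend to zero. Indeed, for $t>1/\gamma$, \eqref{R1} bounds the expected number of particles with $\Qeff>t$ by $Cne^{-(\beta n-C)t}\to0$. For $0<t<t'<1/\gamma$, confine the gas to $\{\Qeff\le t\}$ and integrate over $\{t<\Qeff<t'\}$ in \eqref{I3}. By \eqref{crude} the left side is at least $n^{1-\gamma t'-o(1)}$, so the confining event has probability tending to $0$.

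\subsection{Comparison to earlier results}
The closest work is \cite{A} and \cite{T2}; see also \cite{AT} for Hele--Shaw potentials. Under the hypotheses of \cite{T2}, the upper half of Theorem~\ref{T2}(b) follows from the density bound given there. That paper also notes that its bound misses the correct $\log\log n$ term, which Theorem~\ref{T4}(a) supplies.

For $\beta=1$ and radial $Q$, the Gumbel law is due to Rider \cite{R} and to Chafa\"i and P\'ech\'e \cite{CP}; rates of convergence are in \cite{MM}. In that case $m_n=\frac12\log n-\log\log n+O(1)$, in agreement with Rider's centring. For fixed $\beta$ and quadratic $Q$, the exterior decay was predicted by Can, Forrester, T\'ellez and Wiegmann \cite{CFTW}.

Lambert \cite{La} obtained Poisson statistics in the mean-field regime $\beta n\asymp1$, and \cite{PPT} treats the bulk at intermediate temperatures. For $\beta\gtrsim\log n$, separation and equidistribution are proved in \cite{AR,MR}. We have not found \eqref{inside} in the literature, even for minimizers.

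As to methods, local laws in the bulk at all temperatures were proved by Armstrong and Serfaty \cite{AS}. Lemma~\ref{oscl} is closer in spirit to Cohen and Hern\'andez \cite{CH}, who bound the potential in $L^1$ by resampling one particle. Lemma~\ref{move} combines the transport method of \cite{LS} with the cancellation of first-order terms familiar from Mermin--Wagner arguments \cite{Pf}.

\subsection{What is not proved}
When $\beta_n$ stays away from $0$, we do not identify the term $O(1+\beta)$ in Theorem~\ref{T3}. In that range we therefore obtain the law of the spacings, but no limit law for $Y_1$ itself. We also do not know whether one can take $\gamma_1$ and $\gamma_2$ arbitrarily close to each other in Theorem~\ref{T2}(c).

\appendix

\section{Proof of Lemma \ref{move}}

Choose coordinates in which $p=0$ and the outer normal is $1$. Write $\kappa_0=\kappa(0)$, $\tau_0=\kappa_0\1_\HH\,dA$ and $\jp z=1+|z|$. Constants may depend on $L$. By (vii),
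\begin{equation}\label{flat}
|\tau-\tau_0|(D(0,t))\le Crt^3\qquad(t>0).
\end{equation}

\subsection{Linear statistics}
Every bounded Borel function $f$ satisfies
\begin{equation}\label{lin}
\Big|\int f\,d(\mu-\tau)\Big|\le C\int\big(\osc_{D(z,2)}f\big)\,(T+\lambda(z))\,dA(z).
\end{equation}
To see this, let $\varphi$ be a smooth radial probability density supported in $D(0,1/2)$. We have $|f-f*\varphi*\varphi|(z)\le\osc_{D(z,1)}f$, so \eqref{osc} takes care of this difference. Since $\nabla h=O(|z|^{-2})$ at infinity,
$$\int f*\varphi*\varphi\,d(\mu-\tau)=-\frac14\int\nabla(f*\varphi)\cdot\nabla(h*\varphi)\,dA .$$
Here $|\nabla(f*\varphi)|(z)\le C\osc_{D(z,1)}f$, and $|\nabla(h*\varphi)|\le C(T+\lambda)$ by \eqref{osc}. This proves \eqref{lin}.

Fix a smooth $\vartheta:\R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Let $L_0\ge L+1$ be a large constant and let $s\ge8L_0$. Put
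$$\chi_0=\vartheta(|z|/L_0),\qquad\chi_1=1-\vartheta(2|z|/s),\qquad\chi=\chi_0\chi_1,$$
$$a_0=\chi_0^2/z^2,\qquad a_1=(1-\chi_1^2)/z^2 .$$
The function $z^{-2}$ has mean zero on half-circles. Also $K\subset D(0,C/r)$ and $rs\le\varrho$. So \eqref{lin} and \eqref{flat} give, for $m=1,2$ and $i=0,1$,
\begin{equation}\label{three}
\begin{gathered}
\int\frac{\chi^m}{|z|^2}\,d\mu=\kappa_0\log s+O(T),\qquad\int a_i\,d\mu=O(T),\\
\int_{D(0,s)}\jp z^{-1}d\mu\le CsT .
\end{gathered}
\end{equation}

\subsection{The map}
Put
$$\theta=\pm q/\kappa_0,\qquad v(z)=\theta\chi(z)/\bar z,\qquad\Phi(z)=z+v(z).$$
For large $L_0$ we have $|v|\le1$ and $\|Dv\|\le1/2$. Thus $\mathrm{id}+tv$ is a diffeomorphism for $|t|\le1$. It preserves $U$ and fixes the points of $X$.

We have $\wh h^\Phi(z)-\wh h(z)=\int f\,d\mu$, where $f(w)=\wh\ell(w+v(w)-z)-\wh\ell(w-z)$. The difference $f(w)-2\theta\chi(w)/|w|^2$ is
$$O\big(q\jp z|w|^{-3}\big)\ \text{ if }|w|\ge4\jp z,\qquad O\big(q\jp w^{-2}+q\jp{w-z}^{-2}\big)\ \text{ otherwise.}$$
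By \eqref{osc} its $\mu$-integral is $O(q(T+\lambda(z))^2)$. Now \eqref{three} gives (a). For $|x|\ge2s$ we have $|\ell(w+v(w)-x)-\ell(w-x)|\le C|v(w)|/s$, and \eqref{three} gives (b).

\subsection{The pair term}
Let $B(z,w)=(v(z)-v(w))/(z-w)$, with $B=0$ on the diagonal. Then $|B|\le Cq\jp z^{-1}\jp w^{-1}$. We claim that
\begin{equation}\label{pair}
\iint\re B^2\,d\mu\,d\mu=O(q^2T^2).
\end{equation}
By \eqref{three}, it suffices to show that the symmetric kernel
$$J(z,w)=\re\Big(\theta^{-2}B(z,w)^2-\overline{a_0(z)}a_0(w)+\overline{a_1(z)}a_1(w)\Big)$$
has integral $O(T^2)$.

For $|w|\ge2|z|$ we have $\theta^2J=\re(B^2-v(z)^2/w^2)$, and
$$B+\frac{v(z)}w=\frac{v(w)-zv(z)/w}{w-z}=O(q\jp w^{-2}).$$
For comparable $|z|$ and $|w|$ we estimate each term of $J$ separately. In both cases, for $|z|\le|w|$,
$$|J|\le\frac C{\jp z\jp w^3},\qquad|\nabla J|\le\frac C{\jp z\jp w^3}\Big(\frac1{\jp z}+\frac1{|z-w|}\Big).$$
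The oscillation of $J$ on $D(z,2)\times D(w,1)$ is thus at most
$$C\jp z^{-1}\jp w^{-3}\big(\jp z^{-1}+\jp{z-w}^{-1}\big).$$
This is integrable against $\lambda(z)\lambda(w)$ over $|z|\le|w|$. By symmetry, the integrals of $J$ against $\mu\otimes\mu$ and $\tau\otimes\tau$ differ by $\iint J\,d(\mu-\tau)\,d(\mu+\tau)$. By \eqref{lin} and \eqref{osc}, this is $O(T^2)$.

It remains to integrate against $\tau\otimes\tau$ over $|z|\le|w|$. The kernel vanishes for $|z|\ge s$. By the bound on $|J|$, the regions $|z|\le2L_0$ and $|w|\ge s/2$ contribute $O(1)$. In the remaining region, writing $z/w=te^{i\alpha}$,
$$J=\frac1{|z|^2|w|^2}\re\bigg[e^{2i\alpha}\Big(\Big(\frac{1-te^{-i\alpha}}{1-te^{i\alpha}}\Big)^2-1\Big)\bigg].$$
At a further cost $O(1)$, we replace $\tau$ by $\tau_0$, using \eqref{flat}, and extend this expression to $0<t<1$.

Expand the bracket in powers of $e^{i\alpha}$ and integrate against $dt/t$. Only the powers $e^{il\alpha}$ with $l\ge0$ occur. The coefficient is $1/2$ for $l=0$, and for odd $l$ it is
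$$\frac1{l-2}-\frac1{l+2}=\frac4{l^2-4}.$$
The integral of $e^{il\alpha}$ over the two half-circles is $\pi^2$ for $l=0$, $4/l^2$ for odd $l$, and $0$ otherwise. (Termwise integration is justified by first restricting to $t\le t_1<1$.) The integral of $J$ is therefore a multiple of
$$\frac{\pi^2}2+\sum_{l\ \rm odd}\frac{16}{l^2(l^2-4)}=\frac{\pi^2}2+\sum_{l\ \rm odd}\Big(\frac1{l-2}-\frac1{l+2}\Big)-\sum_{l\ \rm odd}\frac4{l^2}=0 .$$
This proves \eqref{pair}.

\subsection{The cost}
Let $e^{\mathcal L_t}$ be the factor by which the density \eqref{dens}, including the Jacobian, changes under $\mathrm{id}+tv$. For fixed $n$, $\mathcal L_t$ and its first two $t$-derivatives are bounded. Since $\bfE e^{\mathcal L_t}=1$, we have $\bfE\mathcal L_0'=0$. Taylor's formula gives
$$\mathcal L_1-\mathcal L_0'=-\frac bq\Big[\frac12\iint\re B^2\,d\mu\,d\mu+\int\big(\kappa_0|v|^2+\re(\partial^2Q(0)v^2)\big)d\mu\Big]+\mathcal E,$$
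where, by \eqref{osc} and \eqref{three},
$$|\mathcal E|\le\frac{Cb}q\Big[\iint|B|^3d\mu\,d\mu+r\int\jp z|v|^2d\mu\Big]+\frac Cq\int\|Dv\|^2d\mu\le C\beta T^2 .$$
Since $v^2=\theta^2\,\overline{(a_0-a_1)}$, \eqref{three} and \eqref{pair} give
$$\mathcal L_1-\mathcal L_0'=-\beta\log s+O(\beta T^2).$$
Finally $\bfE G=\bfE[G^\Phi e^{\mathcal L_1}]$, and Jensen's inequality proves (c). \qed

\section{Proof of Lemma \ref{mf}}

It suffices to consider a sequence with $\beta,r\to0$ along which $\kappa(y^*)\to\kappa_0$. Choose coordinates with $p=y^*=0$ and $y=L$. Then $\tau\to\kappa_0\1_\HH\,dA$, and by Lemma~\ref{blow}, $V\to V_0=2\kappa_0(\re z)_+^2$ locally uniformly.

\subsection{The profile}
Let $\phi(t)$ be a decreasing solution of
$$\phi'^2=8\big(e^\phi-\kappa_0-\kappa_0(\phi-\log\kappa_0)\big),\qquad\phi(-\infty)=\log\kappa_0 .$$
Then $\phi''=4(e^\phi-\kappa_0)$. As $t\to\infty$, $e^\phi$ has Gaussian decay, so $\phi'+4\kappa_0t$ converges at a Gaussian rate. Translate $\phi$ so that this limit is $0$. The first-order equation then gives
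$$\phi(t)+2\kappa_0t^2\to\log\kappa_0-1 .$$
Regard $\phi$ as a function of $\re z$, and put $h_*=\phi+V_0$. Thus $h_*$ is bounded, $\Delta\phi=e^\phi-\kappa_0$, and $e^{h_*}\to\kappa_0/e$ as $\re z\to\infty$. By scaling, this convergence is uniform for $\kappa_0$ in compact subsets of $(0,\infty)$.

We shall prove that
\begin{equation}\label{conv}
h-\wh h(0)\to h_*-\wh h_*(0)\qquad\text{in }L^1_{\rm loc},\text{ in probability.}
\end{equation}
This implies $\mu'\to e^\phi dA$ vaguely, since the pinned particles carry mass at most $kq\to0$. By \eqref{osc} and \eqref{tail}, the local masses of $\mu$ are uniformly integrable. Hence
$$\wh F(y)=\bfE\int_{D(y,1)}e^{bV}d\mu'\to\int_{D(L,1)}e^{h_*}dA,$$
and, in probability,
$$\Xi_0\to\frac{\int_{D(L,1)}e^{h_*+\wh h_*(L)-\wh h_*}\,e^{-V_0}dA}{\int_{D(L,1)}e^{-V_0}dA}.$$
Both limits tend to $\kappa_0/e$ as $L\to\infty$, which gives the lemma.

\subsection{The limit equation}
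Let $\mathcal X$ be the set of $u\in L^1_{\rm loc}$ for which $u+M|z|^2$ is subharmonic. By \eqref{osc}, \eqref{tail} and the compactness theorem used in Lemma~\ref{gap}, the laws of $h-\wh h(0)$ are tight in $\mathcal X$. Let $u$ be a limit in law. Almost surely $\int_{D(z,1)}|u|\,dA=O(\lambda(z))$. Put $\mu_u=\Delta u+\kappa_0\1_\HH$.

For $g\in C_c^\infty$ write $I_g(u)=\int ge^{b(u-V)}dA$, and let $u_j=h_j-\wh h_j(0)$. Take $g_1,g_2\in C_c^\infty$. Let $\mathcal F$ be bounded and continuous on $\mathcal X$, and zero when the $L^1$ norm on a large disc is large. Then $\mathcal FI_{g_1}$ and $\mathcal FI_{g_2}$ are bounded, by the sub-mean inequality. Integrating first in a free variable $z_j$ gives
$$\bfE\Big[\mathcal F(u_j)\big(g_1(z_j)I_{g_2}(u_j)-g_2(z_j)I_{g_1}(u_j)\big)\Big]=0 .$$
Multiply by $q$, sum over the free $j$, and pass to the limit. This is legitimate for three reasons. First, $u_j-(h-\wh h(0))\to0$ in $L^1_{\rm loc}$, uniformly for bounded $z_j$. Second, convergent sequences in $\mathcal X$ are locally bounded above, so the integrals $I_g$ converge. Third, the local masses of $\mu$ are uniformly integrable.

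As $\mathcal F$ is arbitrary, we find that almost surely
$$\mu_u(g_1)\int g_2e^{u-V_0}dA=\mu_u(g_2)\int g_1e^{u-V_0}dA .$$
So $\mu_u=\xi e^{u-V_0}dA$ for a random constant $\xi\ge0$. If $\xi=0$, the means of $u$ over large discs would decrease quadratically, which is impossible. Hence $\phi_1=u-V_0+\log\xi$ solves $\Delta\phi_1=e^{\phi_1}-\kappa_0$.

\subsection{Uniqueness}
Let $f=|\phi_1-\phi|$. Kato's inequality gives $\Delta f\ge|e^{\phi_1}-e^\phi|$. So $f$ is subharmonic, and $f\le\wh f=O(\lambda)$. Its circular means therefore satisfy $m(R)/\log R\to\alpha$, where $\alpha=2\int\Delta f\,dA<\infty$.

Suppose that $\alpha>0$. Poisson's inequality gives $\max_{|z|=R}f\le\frac{t+1}{t-1}m(tR)$ for every $t>1$. Hence $\max_{|z|=R}f\sim m(R)\to\infty$, and $f\ge1$ on all but a fraction $o(1)$ of the circle $|z|=R$. Since $\phi$ is bounded on $\HH$, this makes $\int_\HH|e^{\phi_1}-e^\phi|\,dA$ infinite, a contradiction. Thus $\alpha=0$ and $\phi_1=\phi$. Since $\wh u(0)=0$, this proves \eqref{conv}. \qed

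\end{document}
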